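\documentclass[12pt,reqno]{amsart}

\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\mk}[1]{\mathfrak{#1}}
\newcommand{\Rl}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\Fd}{\mathbb{F}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\tg}{\widetilde{\mathfrak{g}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Hyperpolar actions and homogeneous hypersurfaces]{Classification of hyperpolar actions and homogeneous hypersurfaces in symmetric spaces of noncompact type}
\author{Claude}
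\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the hyperpolar actions on every Riemannian symmetric space of noncompact type and determine which of them are orbit equivalent. In cohomogeneity one, this yields a list of the homogeneous hypersurfaces in these spaces in which each congruence class occurs exactly once.
\end{abstract}

\maketitle

\section{Introduction}

A proper isometric action of a connected Lie group on a complete Riemannian manifold is hyperpolar if some complete connected flat totally geodesic submanifold, called a section, meets every orbit and always does so orthogonally. The dimension of a section is the cohomogeneity of the action. The simplest examples are the actions of cohomogeneity one, whose nonsingular orbits are precisely the homogeneous hypersurfaces. Two actions are orbit equivalent when their families of orbits are isometrically congruent. A classification up to orbit equivalence has two parts: producing a list that contains every action, and deciding which entries of the list are equivalent. The second part is known as the congruence problem.

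Kollross classified the hyperpolar actions on irreducible symmetric spaces of compact type and later treated the reducible ones, apart from factors of cohomogeneity one (\cite{Ko02}, \cite{Ko17}). In the noncompact setting, most of the work has concerned cohomogeneity one. The spaces of rank one were settled in \cite{BB}, \cite{BT07}, and \cite{DDR}. In higher rank, Berndt and Tamaru classified the actions with no singular orbit or a totally geodesic one (\cite{BT03}, \cite{BT04}), and they reduced the remaining case to the canonical extension and the nilpotent construction (\cite{BT13}). Complete lists for several spaces of rank two followed in \cite{BT13} and \cite{BD}. Solonenko \cite{So} then obtained lists without repetitions for $\mathrm{SL}(3,\Hq)/\mathrm{Sp}(3)$, $\mathrm{SO}(5,\Cx)/\mathrm{SO}(5)$, and the noncompact complex two-plane Grassmannians. Building on work of D\'iaz-Ramos, Dom\'inguez-V\'azquez, and Otero \cite{DDO}, Sanmart\'in-L\'opez and Solonenko \cite{SS} finally listed the cohomogeneity-one actions on all spaces of noncompact type, but they left the congruence problem open. In higher cohomogeneity, two classes of hyperpolar actions have been classified. Those without singular orbits are due to Berndt, D\'iaz-Ramos, and Tamaru \cite{BDT}. Those with a totally geodesic orbit in an irreducible space are accessible by duality (see Koike \cite{Koi} and Kollross \cite{Ko11}).

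In this article we carry out both parts of the classification, with no restriction on the rank, the cohomogeneity, or the orbits. Theorem \ref{classification} says that every hyperpolar action on a symmetric space of noncompact type is orbit equivalent to one with Lie algebra
$$
(\mk{h}_1 \oplus \dots \oplus \mk{h}_k) \oplus (\mk{a}_\Psi \ominus E) \oplus \mk{n}_\Psi .
$$
Here $\Psi$ is a set of simple roots, $\mk{a}_\Psi$ and $\mk{n}_\Psi$ come from the Langlands decomposition of the corresponding parabolic subalgebra, and $E \subseteq \mk{a}_\Psi$ is any subspace. The $\mk{h}_i$ act on the factors of a product decomposition of the boundary component $B_\Psi$. Each of them gives a Hermann action, a cohomogeneity-one action on a hyperbolic space, or one of seven actions related to $G_2$. Theorem \ref{congruence} says that these data are unique up to inner automorphisms in the complex sense and symmetries of the Satake diagram. Theorem \ref{c1} makes this explicit in cohomogeneity one. It extends the theorems of \cite{So} to all symmetric spaces of noncompact type and solves the congruence problem left open in \cite{SS}.

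The earlier approach starts from a maximal subgroup containing the acting group. We first enlarge the group as far as its orbits allow, and then take a \emph{smallest} parabolic subgroup containing its connected normalizer. This use of the Borel--Tits theorem is familiar from the theory of spherical subgroups. The flatness of sections then forces the pieces of a normal space to commute, and the action splits. The only classifications of actions used to prove Theorem \ref{classification} are those quoted in Theorem \ref{known}, so we also obtain new proofs of the main result of \cite{BDT} and, given the rank-one case, of that of \cite{SS}. We do not treat polar actions with nonflat sections, nor spaces with compact or Euclidean factors (for the latter in cohomogeneity one, see \cite{OST}).

Section \ref{preliminaries} fixes the notation, describes the examples, and deals with two special kinds of actions. Section \ref{sec:classification} reduces every hyperpolar action to these two kinds. Section \ref{sec:congruence} solves the congruence problem, and Section \ref{sec:c1} is devoted to homogeneous hypersurfaces.

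\section{Preliminaries}\label{preliminaries}

Our notation is close to that of \cite{So}. The structure theory we use can be found in \cite{Kn}.

\subsection{Parabolic subalgebras.}
Let $M = G/K$ be a symmetric space of noncompact type, possibly reducible, where $G = I^0(M)$ and $K$ is the stabilizer of a point $o$. Let $\mk{g} = \mk{k} \oplus \mk{p}$ be the Cartan decomposition and $\theta$ the Cartan involution. The metric on $\mk{p} \cong T_oM$ is the restriction of an invariant form $B$ that is a positive multiple of the Killing form on each simple ideal. We identify $I(M)$ with the group of automorphisms of $\mk{g}$ preserving $B$. The symbol $\ominus$ refers to the inner product $\langle X,Y \rangle = -B(X,\theta Y)$, whereas $U^\perp$ is the orthogonal complement of $U$ in $\mk{g}$ with respect to $B$.

Fix a maximal abelian subspace $\mk{a} \subseteq \mk{p}$, with restricted root system $\Sigma$, simple roots $\Lambda$, root vectors $H_\beta \in \mk{a}$, and Iwasawa decomposition $\mk{g} = \mk{k} \oplus \mk{a} \oplus \mk{n}$. For $\Phi \subseteq \Lambda$, let $\mk{a}_\Phi = \bigcap_{\alpha \in \Phi} \ker\alpha$ and let $\mk{l}_\Phi$ be its centralizer. Let $\mk{q}_\Phi = \mk{l}_\Phi \oplus \mk{n}_\Phi$ be the corresponding parabolic subalgebra containing $\mk{n}$. There is an orthogonal decomposition into ideals
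$$
\mk{l}_\Phi = \mk{c}_\Phi \oplus \tg_\Phi \oplus \mk{a}_\Phi,
$$
where $\mk{c}_\Phi \subseteq \mk{k}$ and $\tg_\Phi$ is the isometry Lie algebra of the boundary component $B_\Phi$ (see \cite[Subsection 2.4]{So}). The simple ideals of $\tg_\Phi$ correspond to the connected components of $\Phi$. We put $\mk{b}_\Phi = \tg_\Phi \cap \mk{p}$ and $\mk{l}'_\Phi = \tg_\Phi \oplus \mk{a}_\Phi$. The latter is the subalgebra generated by $\mk{l}_\Phi \cap \mk{p}$.

The level of a root is the sum of its coefficients at the elements of $\Lambda \setminus \Phi$. It defines a grading $\mk{n}_\Phi = \bigoplus_{k \geqslant 1} \mk{n}_\Phi^k$. We will use two standard facts repeatedly.

\begin{enumerate}[(R1)]
\item If $0 \neq Z \in \mk{g}_\beta$, then $[\theta Z, Z] = \|Z\|^2 H_\beta$. If $\gamma \in \Sigma$ and $k = -2\langle \gamma,\beta \rangle / \langle \beta,\beta \rangle$ is positive, then $\ad(Z)^k \colon \mk{g}_\gamma \to \mk{g}_{\gamma + k\beta}$ is bijective, by the representation theory of $\mk{sl}_2$. In particular, $\ad(Z)$ is injective on $\mk{g}_\gamma$.
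\item The simple root spaces generate $\mk{n}$. Hence $\mk{n}_\Phi^1 = \mk{n}_\Phi \ominus [\mk{n}_\Phi,\mk{n}_\Phi]$. This space is the sum of the $\mk{a}_\Phi$-weight spaces $\mk{n}_{\Phi,\alpha} \supseteq \mk{g}_\alpha$, $\alpha \in \Lambda \setminus \Phi$, and $\mk{g}_\alpha$ generates $\mk{n}_{\Phi,\alpha}$ as an $\mk{l}'_\Phi$-module. A nonzero submodule of $\mk{n}_{\Phi,\alpha}$ is the sum of its intersections with the root spaces. It meets $\mk{g}_\alpha$ nontrivially, because its orthogonal complement is a proper submodule.
\end{enumerate}

We write $\mathbf{G}$ for the connected adjoint algebraic group over $\Rl$ with Lie algebra $\mk{g}$, and $\mathbf{Q}_\Phi$ and $\mathbf{L}_\Phi$ for its connected algebraic subgroups with Lie algebras $\mk{q}_\Phi$ and $\mk{l}_\Phi$.

\subsection{Sections and Killing fields.}
As our actions are proper, it suffices to consider closed connected subgroups $H \subseteq G$. The normal space of $H \cdot o$ at $o$ is $\nu = \mk{p} \cap \mk{h}^\perp$. Let $X^*$ denote the Killing field of $X \in \mk{g}$. If $\mk{s} \subseteq \mk{p}$ is abelian, $\xi \in \mk{s}$, and $g \in G$, then the invariance of $B$ gives
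\begin{equation}\label{killing}
\big\langle X^*_p, (\Ad(g)\xi)^*_p \big\rangle = B(X, \Ad(g)\xi) \quad \text{for all } p \in g\exp(\mk{s}) \cdot o.
\end{equation}
The vectors $(\Ad(g)\xi)^*_p$ have length $\|\xi\|$ and fill the tangent space of this flat at $p$.

We will use the slice theorem for polar actions \cite{PT}: if a section passes through $p$, its tangent space is a section for the slice representation of the identity component of the stabilizer $H_p$. The next criterion is essentially known (compare \cite{BDT} and \cite{Ko17}).

\begin{lemma}\label{criterion}
The action of $H$ is hyperpolar if and only if $\nu$ contains an abelian subspace $\mk{s}$ meeting every orbit of $(H \cap K)^0$ in $\nu$. In that case, $\exp(\mk{s}) \cdot o$ is a section, and for $\xi,\eta \in \nu$ we have
\begin{equation}\label{commute}
\langle [\mk{h} \cap \mk{k}, \xi], \eta \rangle = 0 \quad \Longrightarrow \quad [\xi,\eta] = 0.
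\end{equation}
In particular, an $(\mk{h} \cap \mk{k})$-invariant subspace of $\nu$ commutes with its orthogonal complement in $\nu$.
\end{lemma}

\begin{proof}
The condition is necessary by the slice theorem. Suppose it holds. Since $H \cdot o$ is closed, $\exp(\nu) \cdot o$ meets every orbit, and hence so does the flat $\exp(\mk{s}) \cdot o$. This flat is orthogonal to the orbits by \eqref{killing}.

To prove \eqref{commute}, we may assume $\xi \in \mk{s}$. The vector $\eta$ is normal to the orbit of $\xi$ in the slice representation. Applying the slice theorem to this polar representation, we can move $\eta$ into $\mk{s}$ by an element fixing $\xi$.
\end{proof}

For a hyperpolar action, let $\mk{d}$ be the linear span of $\Ad(H)\mk{s}$. Equivalently, $\mk{d}$ is the smallest $\mk{h}$-invariant subspace of $\mk{g}$ containing $\nu$.

\begin{lemma}\label{saturation}
Let $H$ act hyperpolarly on $M$.
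\begin{enumerate}[\normalfont (1)]
\item For every orbit $S$ of $H$, the Lie algebra of Killing fields tangent to $S$ is $\mk{d}^\perp$. Consequently, $\mk{d}$ depends only on the orbits, and two hyperpolar actions with one orbit in common have the same orbits.
\item If $X \in \mk{g}$ normalizes $\mk{h}$ and is either nilpotent or elliptic (that is, conjugate to an element of $\mk{k}$), then $X \in \mk{d}^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each section $h\exp(\mk{s}) \cdot o$, $h \in H$, meets $S$ orthogonally, and each normal vector of $S$ is tangent to one of them. So (1) follows from \eqref{killing}.

In (2), we have $\Ad(h)X \in X + \mk{h}$ for $h \in H$, since $H$ is connected. Therefore $B(X,\Ad(h)\xi) = B(X,\xi)$ for $\xi \in \mk{s}$. The sections cover $M$, so \eqref{killing} gives
$$
|B(X,\xi)| \leqslant \|\xi\| \inf_{p \in M} \|X^*_p\|.
$$
If $X$ is elliptic, $X^*$ has a zero. If $X$ is nilpotent, it is conjugate to each of its positive multiples by the Jacobson--Morozov theorem. In both cases the infimum vanishes, and so $X \in \mk{d}^\perp$.
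\end{proof}

We call $H$ \textbf{saturated} if $\mk{h} = \mk{d}^\perp$. By (1), the identity component of the stabilizer of any orbit is a closed saturated group with the same orbits as $H$. If $H$ is saturated, then
\begin{equation}\label{maximality}
\text{every subalgebra } \mk{h}' \text{ with } \mk{h} \subseteq \mk{h}' \subseteq \nu^\perp \text{ equals } \mk{h},
\end{equation}
because $(\mk{h}')^\perp$ is an $\mk{h}$-invariant subspace containing $\nu$.

\subsection{Classes of hyperpolar actions.}\label{classes}
We call an action on $M$ \textbf{elementary} if it is orbit equivalent to that of a connected group with one of the following Lie algebras $\mk{h}$.

\begin{enumerate}[(E1)]
\item \emph{Hermann actions.} Here $\mk{h} = \mk{g}^\sigma$ is the fixed subalgebra of an involution $\sigma \neq \mathrm{id}$. We require that either $\mk{g}$ is simple, or it has two simple ideals and $\sigma$ interchanges them. In the latter case $\mk{h}$ is the graph of an isomorphism, and the action is called diagonal.
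\item \emph{Actions on hyperbolic spaces.} Here $\Lambda = \{\alpha\}$ and
$$
\mk{h} = N_{\mk{k}_0}(\mk{v}) \oplus \mk{a} \oplus (\mk{g}_\alpha \ominus \mk{v}) \oplus \mk{g}_{2\alpha}.
$$
The subspace $\mk{v} \subseteq \mk{g}_\alpha$ is either a line or protohomogeneous. The latter means that $\dim \mk{v} \geqslant 2$ and the normalizer of $\mk{v}$ in $K_0 = Z_K(\mk{a})$ is transitive on its unit sphere.
\item \emph{The five reductive exceptions} from \cite{BT04}:
$$
\mk{g}_2^2 \subset \mk{so}(3,4), \quad \mk{g}_2^\Cx \subset \mk{so}(7,\Cx), \quad \mk{sl}(3,\Rl) \subset \mk{g}_2^2, \quad \mk{su}(1,2) \subset \mk{g}_2^2, \quad \mk{sl}(3,\Cx) \subset \mk{g}_2^\Cx.
$$
\item \emph{The two nonreductive exceptions} from \cite{BT13}. Here $\mk{g}$ is $\mk{g}_2^2$ or $\mk{g}_2^\Cx$, the set $\Phi$ consists of the long simple root, and $\mk{h} = \mk{l}_\Phi \oplus \mk{n}_\Phi^2 \oplus \mk{n}_\Phi^3$.
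\end{enumerate}

The actions (E2)--(E4) have cohomogeneity one. In (E1) we may assume that $\sigma$ commutes with $\theta$. For $\mk{g}$ simple, $\nu$ is the $\mk{p}$-part of the reductive Lie algebra $\mk{g}^{\sigma\theta}$, and any maximal abelian subspace of it satisfies Lemma \ref{criterion}. The same holds for diagonal actions after rescaling one component of $\nu$. Thus all elementary actions are hyperpolar, and none is transitive.

A \textbf{datum} is a triple $(\Psi,\F,E)$, where $\Psi \subseteq \Lambda$, $E \subseteq \mk{a}_\Psi$ is a linear subspace, and $\F$ is the family of orbits of a product of elementary actions on the factors of some decomposition $B_\Psi = M_1 \times \dots \times M_k$. We allow $\Psi = \varnothing$ and $\Psi = \Lambda$. If $\mk{h}_\Psi \subseteq \tg_\Psi$ is the Lie algebra of the product action, we consider the subalgebra
\begin{equation}\label{standard}
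\mk{h}_\Psi \oplus (\mk{a}_\Psi \ominus E) \oplus \mk{n}_\Psi
\end{equation}
and the corresponding closed connected subgroup $H_{\Psi,\F,E}$. In the horospherical decomposition $M \cong B_\Psi \times A_\Psi \times N_\Psi$, its orbits are the sets $S \times a\exp(\mk{a}_\Psi \ominus E) \times N_\Psi$ with $S \in \F$ and $a \in A_\Psi$. Hence they depend only on the datum. For $E = 0$ this is the canonical extension of \cite{BT13}, and the freedom to choose $E$ already appears in \cite{BDT}.

If $\nu_\Psi$ and $\mk{s}_\Psi$ are as in Lemma \ref{criterion} for $\F$, then $\nu = \nu_\Psi \oplus E$, and $\mk{s}_\Psi \oplus E$ satisfies that lemma. So $H_{\Psi,\F,E}$ acts hyperpolarly, and its cohomogeneity is that of $\F$ plus $\dim E$.

\subsection{Actions with a totally geodesic orbit.}
We rely on the following results.

\begin{theorem}\label{known}\leavevmode
\begin{enumerate}[\normalfont (1)]
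\item {\normalfont (\cite{Ko02}; see also \cite[Theorem A]{Ko17}.)} A hyperpolar action of cohomogeneity at least two on a simply connected irreducible symmetric space of compact type has the same orbits as a connected group whose Lie algebra is the fixed subalgebra of an involution of the isometry Lie algebra.
\item {\normalfont (\cite{BB}, \cite{BT04}.)} A totally geodesic singular orbit of a cohomogeneity-one action on an irreducible symmetric space of noncompact type is either reflective (the fixed set of an involutive isometry) or congruent to the singular orbit of one of the actions {\normalfont (E3)}.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{faithful}
Let $\mk{g}$ be simple and $\mk{r} \subsetneq \mk{g}$ a $\theta$-stable subalgebra. Then no nonzero $X \in \mk{r} \cap \mk{p}$ commutes with $\mk{r}^\perp \cap \mk{p}$.
\end{lemma}

\begin{proof}
The operator $\ad(X)$ maps $\mk{r}^\perp \cap \mk{k}$ into $\mk{r}^\perp \cap \mk{p}$. If it kills the latter space, then $\ad(X)^2$ vanishes on $\mk{r}^\perp$, and so does the self-adjoint operator $\ad(X)$. But the kernel of the representation of $\mk{r}$ on $\mk{r}^\perp$ is a proper ideal of $\mk{g} = \mk{r} \oplus \mk{r}^\perp$, hence zero.
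\end{proof}

The following consequence of Theorem \ref{known} is essentially contained in \cite{Koi} and \cite{Ko11}. We include a proof of the form we need.

\begin{proposition}\label{totgeod}
If $M$ is irreducible, every nontransitive hyperpolar action on $M$ with a totally geodesic orbit is elementary.
\end{proposition}

\begin{proof}
Let $S = H \cdot o$ be totally geodesic. A totally geodesic hypersurface is reflective, and a reflective submanifold with reflection $\sigma$ is an orbit of $\mk{g}^\sigma$. So in cohomogeneity one the claim follows from Theorem \ref{known}(2) and Lemma \ref{saturation}(1).

Now let the cohomogeneity be at least two, and assume $H$ is saturated. The geodesic symmetry at $o$ preserves $S$, so $\mk{h}$ is $\theta$-stable. It is maximal among the proper $\theta$-stable subalgebras. Indeed, if $\mk{r} \supseteq \mk{h}$ is another one, then $\mk{r} \cap \nu$ commutes with $\mk{r}^\perp \cap \mk{p}$ by Lemma \ref{criterion}. It therefore vanishes by Lemma \ref{faithful}, and $\mk{r} = \mk{h}$ by \eqref{maximality}.

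Consider $\mk{h}^* = (\mk{h} \cap \mk{k}) \oplus i(\mk{h} \cap \mk{p})$ inside $\mk{g}^* = \mk{k} \oplus i\mk{p}$. It is again a maximal proper $\theta$-stable subalgebra. It is not an ideal, since $\mk{g}$ is simple and $\mk{h} \neq 0$. Hence it is its own normalizer, and it defines a closed connected group $H^*$ of isometries of the simply connected compact dual of $M$. The slice representations of $\mk{h}$ and $\mk{h}^*$ at the base points agree. The proof of Lemma \ref{criterion} thus shows that $H^*$ acts hyperpolarly, with the same cohomogeneity as $H$.

By Theorem \ref{known}(1), the fixed subalgebra $\mk{f}$ of some involution of $\mk{g}^*$ is tangent to all orbits of $H^*$. The Killing fields with this property form a proper $\theta$-stable subalgebra containing $\mk{h}^*$, so $\mk{f} \subseteq \mk{h}^*$. It follows that
$$
[(\mk{h}^*)^\perp,(\mk{h}^*)^\perp] \subseteq [\mk{f}^\perp,\mk{f}^\perp] \subseteq \mk{f} \subseteq \mk{h}^*.
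$$
As $\mk{h}$ and $\mk{h}^*$ have the same complexification, $[\mk{h}^\perp,\mk{h}^\perp] \subseteq \mk{h}$. Thus $\mk{h}$ is the fixed subalgebra of an involution.
\end{proof}

\subsection{The nilpotent construction.}
We will only need the nilpotent construction for subspaces invariant under all of $\mk{l}'_\Phi$. The special roles of the root systems $B_r$, $BC_r$, and $G_2$ below parallel those found in \cite{SS} in cohomogeneity one.

\begin{proposition}\label{nilpotent}
Let $M$ be irreducible and $\Phi = \Lambda \setminus \{\alpha\}$. Suppose $H$ acts hyperpolarly and $\mk{h} = \mk{r} \oplus (\mk{n}_\Phi \ominus \mk{v})$, where $\mk{l}'_\Phi \subseteq \mk{r} \subseteq \mk{l}_\Phi$ and $0 \neq \mk{v} \subseteq \mk{n}_\Phi^1$. Then the action is elementary.
\end{proposition}

\begin{proof}
We have $\nu = (1-\theta)\mk{v}$. In rank one the sections are geodesics, so the action is of type (E2). Assume the rank $r$ is at least two, and put $\mk{w} = \mk{n}_\Phi^1 \ominus \mk{v}$. Both $\mk{v}$ and $\mk{w}$ are $\mk{l}'_\Phi$-modules. Hence $B([\theta\mk{w},\mk{v}],\mk{l}'_\Phi) = B(\theta\mk{w},[\mk{v},\mk{l}'_\Phi]) = 0$, that is,
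\begin{equation}\label{vw}
[\theta\mk{w},\mk{v}] \subseteq \mk{c}_\Phi \subseteq \mk{k}.
\end{equation}

We first show that $H \cdot o$ is totally geodesic whenever
\begin{equation}\label{tgcondition}
\mk{n}_\Phi^3 = 0 \quad \text{and} \quad [\mk{v},\mk{w}] = 0,
\end{equation}
so that Proposition \ref{totgeod} applies. For $X \in \mk{h}$, the second fundamental form of the orbit in the direction $X_\mk{p}$ is the normal part of $\ad(X_\mk{k})$. It thus suffices to check that $\ad(X_\mk{k})$ preserves $\nu$. This is clear for $X \in \mk{r}$. For $X \in \mk{w} \oplus \mk{n}_\Phi^2$ and $Y \in \mk{v}$, we have $[X,Y] = 0$ and therefore
$$
[X + \theta X, Y - \theta Y] = (1-\theta)[\theta X,Y].
$$
If $X \in \mk{w}$, this vanishes by \eqref{vw}. If $X \in \mk{n}_\Phi^2$, then $[\theta X,Y] \in \theta\mk{n}_\Phi^1$ and $B([\theta X,Y],\mk{w}) = B(\theta X,[Y,\mk{w}]) = 0$. So $[\theta X,Y] \in \theta\mk{v}$, as required.

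\textit{Case 1:} $\mk{w} \neq 0$. Take $X \in \mk{v} \cap \mk{g}_\beta$ and $Y \in \mk{w} \cap \mk{g}_\gamma$ with $\beta \neq \gamma$. By \eqref{vw}, $[\theta X,Y] \in \mk{k} \cap \mk{g}_{\gamma - \beta} = 0$. Hence
\begin{equation}\label{norm}
\|[X,Y]\|^2 = -\langle Y,[\theta X,[X,Y]] \rangle = -\langle \beta,\gamma \rangle \|X\|^2 \|Y\|^2.
\end{equation}
Let $\delta$ be a neighbor of $\alpha$ in the Dynkin diagram. By (R1) and (R2), we can take $\beta = \alpha$ and $\gamma = \alpha + \delta$ with $X,Y \neq 0$, which gives $\langle \alpha,\alpha + \delta \rangle \leqslant 0$. So $\alpha$ is strictly shorter than each of its neighbors. This means that $\Sigma$ is of type $G_2$, $B_r$, or $BC_r$, and $\alpha$ is the short simple root.

For $G_2$, the space $\mk{n}_\Phi^1$ is the tautological module of $\tg_\Phi = \mk{sl}(2,\Rl)$ or $\mk{sl}(2,\Cx)$. It is irreducible over $\Rl$, contrary to $\mk{v},\mk{w} \neq 0$.

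For $B_r$ and $BC_r$ we have $\mk{n}_\Phi^3 = 0$, and the roots of level one are the mutually orthogonal roots $e_1,\dots,e_r$. By \eqref{norm}, $\mk{v} \cap \mk{g}_{e_i}$ commutes with $\mk{w} \cap \mk{g}_{e_j}$ for $i \neq j$. Now let $X \in \mk{v} \cap \mk{g}_{e_i}$ and $Y \in \mk{w} \cap \mk{g}_{e_i}$. Choose $j \neq i$ and $0 \neq Z \in \mk{g}_{e_i - e_j} \subseteq \mk{l}'_\Phi$. By (R1), $Y = [Z,Y']$ for some $Y' \in \mk{w} \cap \mk{g}_{e_j}$. The vector $X$ commutes with $Y'$, and it commutes with $Z$ because $2e_i - e_j$ is not a root. So $[X,Y] = 0$, and \eqref{tgcondition} holds.

\textit{Case 2:} $\mk{w} = 0$. In view of \eqref{tgcondition}, we may assume $\mk{n}_\Phi^3 \neq 0$. Then $\alpha$ has coefficient at least $3$ in the highest root, and $\Sigma$ is exceptional. If $\Sigma$ is of type $G_2$, then $\alpha$ is short, and $H \cdot o$ is an orbit of an action (E4). Lemma \ref{saturation}(1) finishes this case.

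To exclude the other types, let $\beta$ and $\gamma$ be roots of level one with $\beta - \gamma \notin \Sigma \cup \{0\}$. For $X \in \mk{g}_\beta$ and $Y \in \mk{g}_\gamma$ we have $\langle [\mk{l}_\Phi,X],Y \rangle = 0$, so \eqref{commute} gives
$$
0 = [X - \theta X,Y - \theta Y] = (1 + \theta)[X,Y].
$$
By (R1), this forces $\langle \beta,\gamma \rangle \geqslant 0$. In types $E_6$, $E_7$, and $E_8$, any two roots of level one whose sum is a root violate this, and such roots exist because $\mk{n}_\Phi^2 \neq 0$. In type $F_4$, number the simple roots so that the highest root is $2\alpha_1 + 3\alpha_2 + 4\alpha_3 + 2\alpha_4$. A violating pair is $(\alpha_1 + \alpha_2, \alpha_2 + 2\alpha_3)$ if $\alpha = \alpha_2$, and $(\alpha_2 + \alpha_3, \alpha_3 + \alpha_4)$ if $\alpha = \alpha_3$.
\end{proof}

\section{Classification of hyperpolar actions}\label{sec:classification}

In this section we show that Subsection \ref{classes} accounts for all hyperpolar actions.

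\begin{theorem}\label{classification}
Let $M$ be a Riemannian symmetric space of noncompact type. A closed connected subgroup $H \subseteq I^0(M)$ acts hyperpolarly on $M$ if and only if its action is orbit equivalent to that of $H_{\Psi,\F,E}$ for some datum $(\Psi,\F,E)$.
\end{theorem}

\begin{proof}
We have seen that the condition is sufficient. Let $H$ act hyperpolarly. We may assume it is saturated.

\textit{Step 1: a normal form.} We claim that, after conjugating $H$ in $G$, there is $\Phi \subseteq \Lambda$ such that
\begin{equation}\label{normalform}
\mk{h} = \mk{r} \oplus \mk{u}, \qquad \mk{r} = \mk{r}' \oplus V,
\end{equation}
where $\mk{r}' \subseteq \mk{c}_\Phi \oplus \tg_\Phi$ is a $\theta$-stable subalgebra, $V \subseteq \mk{a}_\Phi$, and $\mk{u} \subseteq \mk{n}_\Phi$.

The normalizer $\mk{y}$ of $\mk{h}$ is the Lie algebra of a connected algebraic subgroup $\mathbf{Y} \subseteq \mathbf{G}$. Among the parabolic $\Rl$-subgroups containing $\mathbf{Y}$, including $\mathbf{G}$ itself, choose a minimal one $\mathbf{Q}$. By the Borel--Tits theorem \cite{BoT}, a connected nonreductive $\Rl$-subgroup of a connected reductive group lies in a proper parabolic $\Rl$-subgroup. So the image of $\mathbf{Y}$ in $\mathbf{Q}/R_u(\mathbf{Q})$ is reductive, and the unipotent radicals satisfy $R_u(\mathbf{Y}) \subseteq R_u(\mathbf{Q})$.

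By Mostow's theorems, a Levi subgroup of $\mathbf{Y}$ lies in a Levi subgroup of $\mathbf{Q}$ (\cite{Mo56}), and some Cartan involution preserves both (\cite{Mo55}). After conjugation, we may therefore assume that $\mathbf{Q} = \mathbf{Q}_\Phi$ and $\mk{y} = \mk{y}_0 \oplus \mk{u}$, with $\mk{y}_0 \subseteq \mk{l}_\Phi$ stable under $\theta$ and $\mk{u} \subseteq \mk{n}_\Phi$.

Let $\mk{z}$ be the center of $\mk{y}_0$, and put $\mk{r}' = [\mk{y}_0,\mk{y}_0] \oplus (\mk{z} \cap \mk{k})$. The space $\mk{r}' \oplus \mk{u}$ is spanned by elliptic and nilpotent elements, so it lies in $\mk{h}$ by Lemma \ref{saturation}(2). For $Z \in \mk{z} \cap \mk{p}$, the eigenspaces of $\ad(Z)$ in $\mk{l}_\Phi$ with nonnegative eigenvalues span, together with $\mk{n}_\Phi$, a parabolic subalgebra containing $\mk{y}$. By the minimality of $\mathbf{Q}$, it equals $\mk{q}_\Phi$, and so $Z \in \mk{a}_\Phi$. This proves \eqref{normalform} with $V = \mk{h} \cap \mk{z} \cap \mk{p}$.

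Put $\nu_0 = \mk{b}_\Phi \ominus (\mk{r}' \cap \mk{p})$, $E = \mk{a}_\Phi \ominus V$, and $\mk{v} = \mk{n}_\Phi \ominus \mk{u}$. Since $\mk{r}$ is $\theta$-stable and preserves $\mk{u}$, it preserves $\mk{v}$. We obtain a decomposition
$$
\nu = \nu_0 \oplus E \oplus (1-\theta)\mk{v}
$$
into orthogonal subspaces invariant under $\mk{h} \cap \mk{k} = \mk{r} \cap \mk{k}$.

\textit{Step 2: the subspace $\mk{v}$.} By Lemma \ref{criterion}, $\nu_0 \oplus E$ commutes with $(1-\theta)\mk{v}$. Since $\mk{l}_\Phi$ preserves both $\mk{n}_\Phi$ and $\theta\mk{n}_\Phi$, this means that
\begin{equation}\label{kills}
[\nu_0 \oplus E,\mk{v}] = 0.
\end{equation}
Thus $\mk{v}$ is invariant under $\mk{l}_\Phi \cap \mk{p} = (\mk{r} \cap \mk{p}) \oplus \nu_0 \oplus E$, and so it is an $\mk{l}'_\Phi$-module.

Let $\mk{v} = \bigoplus_\lambda \mk{v}_\lambda$ be its decomposition into $\mk{a}_\Phi$-weight spaces. They are $\mk{r}$-invariant, so $(1-\theta)\mk{v}_\lambda$ and $(1-\theta)\mk{v}_\mu$ commute for $\lambda \neq \mu$. The four weights $\pm\lambda \pm \mu$ are distinct, whence
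\begin{equation}\label{weights}
[\mk{v}_\lambda,\mk{v}_\mu] = [\theta\mk{v}_\lambda,\mk{v}_\mu] = 0 \quad \text{for } \lambda \neq \mu.
\end{equation}
In particular $[\theta\mk{v},\mk{v}] \subseteq \mk{l}_\Phi$, so $\langle [\mk{v},\mk{n}_\Phi],\mk{v} \rangle = \langle \mk{n}_\Phi,[\theta\mk{v},\mk{v}] \rangle = 0$. We also have $[\mk{u},\mk{u}] \subseteq \mk{u}$. Hence $\mk{v}$ is orthogonal to $[\mk{n}_\Phi,\mk{n}_\Phi]$. By (R2), there is a subset $\Delta \subseteq \Lambda \setminus \Phi$ such that
$$
\mk{v} = \bigoplus_{\alpha \in \Delta} \mk{v}_\alpha, \qquad \mk{v}_\alpha \subseteq \mk{n}_{\Phi,\alpha}, \qquad \mk{v}_\alpha \cap \mk{g}_\alpha \neq 0.
$$

\textit{Step 3: the components of $\Omega = \Phi \cup \Delta$.} Each connected component of $\Omega$ contains at most one element of $\Delta$. Otherwise there is a path $\alpha,\beta_1,\dots,\beta_m,\alpha'$ in the Dynkin diagram with $\alpha,\alpha' \in \Delta$, all $\beta_i \in \Phi$, and $m \geqslant 0$. Applying (R1) along the path, we find a nonzero $X \in \mk{v}_\alpha \cap \mk{g}_\gamma$, where $\gamma = \alpha + \beta_1 + \dots + \beta_m$. Since $\langle \gamma,\alpha' \rangle < 0$, the vector $X$ does not commute with $\mk{v}_{\alpha'} \cap \mk{g}_{\alpha'}$. This contradicts \eqref{weights}.

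Let $\Omega_\alpha$ be the component containing $\alpha \in \Delta$, and let $\Phi_0$ be the union of the components that do not meet $\Delta$. Roots have connected support, so $\mk{v}_\alpha \subseteq \tg_{\Omega_\alpha}$. By \eqref{kills}, every $\alpha \in \Delta$ vanishes on $E$, so $E \subseteq \mk{a}_\Omega$.

Again by \eqref{kills}, $\nu_0$ lies in the kernel of the representation of $\tg_\Phi$ on $\mk{v}$, which is a sum of simple ideals. Each component of $\Phi$ contained in $\Omega_\alpha$ has a root $\beta$ adjacent to $\alpha$, and $H_\beta$ acts nontrivially on $\mk{v}_\alpha \cap \mk{g}_\alpha$. Therefore $\nu_0 \subseteq \tg_{\Phi_0}$.

\textit{Step 4: the subspace $\nu_0$.} Let $\mk{e}$ be a simple ideal of $\tg_{\Phi_0}$, and suppose the projection $\mk{r}_\mk{e}$ of $\mk{r}$ to $\mk{e}$ is proper. Then $\nu_\mk{e} = \mk{e} \cap \mk{p} \cap \mk{r}_\mk{e}^\perp$ is an $(\mk{h} \cap \mk{k})$-invariant subspace of $\nu_0$. The projection of $\nu_0 \ominus \nu_\mk{e}$ to $\mk{e}$ lies in $\mk{r}_\mk{e} \cap \mk{p}$, and it commutes with $\nu_\mk{e}$ by Lemma \ref{criterion}. By Lemma \ref{faithful}, it is zero. Hence $\nu_0 = \nu_\mk{e} \oplus (\nu_0 \cap \mk{e}^\perp)$.

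Now project $\mk{r}$ to the sum of the remaining simple ideals of $\tg_{\Phi_0}$. The image maps onto each of them. By Goursat's lemma, these ideals fall into groups of isomorphic ones, and the image is the sum of one diagonal subalgebra for each group. The space $\nu_0$ splits accordingly.

For a group consisting of $m$ copies of $\mk{e}$, the corresponding summand of $\nu_0$ is $(\mk{e} \cap \mk{p}) \otimes T$. Here $T = \{t \in \Rl^m \mid \sum c_it_i = 0\}$, and the $c_i > 0$ are the scaling constants of the metric. If $m \geqslant 3$, we can choose $t,t' \in T$ with $\sum c_it_it'_i = 0$ and $t_1t'_1 \neq 0$. Then $(\mk{e} \cap \mk{p}) \otimes t$ and $(\mk{e} \cap \mk{p}) \otimes t'$ are orthogonal invariant subspaces that do not commute, contrary to Lemma \ref{criterion}. So $m \leqslant 2$.

\textit{Step 5: splitting the action.} We have obtained a decomposition into ideals $\tg_\Omega = \mk{e}_1 \oplus \dots \oplus \mk{e}_n$ such that $\nu = E \oplus \nu_1 \oplus \dots \oplus \nu_n$ with $\nu_i \subseteq \mk{e}_i$. Let $\mk{h}_i$ be the image of $\mk{h} \subseteq \mk{q}_\Omega$ under the projection $\mk{q}_\Omega \to \mk{e}_i$. Each $\mk{e}_i$ is of one of four kinds:
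\begin{enumerate}[(a)]
\item $\mk{e}_i = \tg_{\Omega_\alpha}$ and $\nu_i = (1-\theta)\mk{v}_\alpha$ for some $\alpha \in \Delta$;
\item $\mk{e}_i$ is simple and $\mk{h}_i$ is a proper $\theta$-stable subalgebra;
\item $\mk{e}_i$ has two simple ideals and $\mk{h}_i$ is diagonal;
\item $\mk{h}_i = \mk{e}_i$.
\end{enumerate}
The subalgebra
$$
\mk{c}_\Omega \oplus \mk{h}_1 \oplus \dots \oplus \mk{h}_n \oplus (\mk{a}_\Omega \ominus E) \oplus \mk{n}_\Omega
$$
contains $\mk{h}$ and lies in $\nu^\perp$, so it equals $\mk{h}$ by \eqref{maximality}. Thus $\mk{h}_i = \mk{h} \cap \mk{e}_i$ is the Lie algebra of a closed group of isometries of the corresponding factor of $B_\Omega$, with normal space $\nu_i$. This group acts hyperpolarly, because the projection of $\mk{s}$ to $\nu_i$ satisfies Lemma \ref{criterion}.

In case (a), $\mk{h}_i$ is the sum of the projections of $\mk{r}$ and $\mk{u}$. Its normal space is $(1-\theta)\mk{v}_\alpha$, so it has the form required in Proposition \ref{nilpotent}, and the action is elementary. In case (b), the orbit through $o$ is totally geodesic, and the action is elementary by Proposition \ref{totgeod}. In case (c), it is elementary by definition.

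Let $\Psi \subseteq \Omega$ correspond to the ideals of kinds (a)--(c), and let $\mk{h}_\Psi$ be the sum of their $\mk{h}_i$. We obtain a datum $(\Psi,\F,E)$. Its Lie algebra \eqref{standard} lies in $\mk{h}$ and has the same normal space at $o$. The two groups therefore have the same orbit through $o$, and by Lemma \ref{saturation}(1) all their orbits coincide.
\end{proof}

\section{The congruence problem}\label{sec:congruence}

In this section we determine when two data give orbit equivalent actions. Equivalent actions on $B_\Psi$ may have inequivalent canonical extensions (see \cite{BT13}), so we need a finer equivalence relation on the boundary component.

Let $G^\sharp = \mathbf{G}(\Rl)$ be the group of automorphisms of $\mk{g}$ that become inner on $\mk{g} \otimes \Cx$. We have $G \subseteq G^\sharp \subseteq I(M)$, and we put $\Gamma = I(M)/G^\sharp$. An isomorphism of real semisimple Lie algebras induces an isomorphism of their Satake diagrams. The latter determines the former up to $G^\sharp$, and every isomorphism of Satake diagrams arises in this way (see \cite[2.7]{Ti}). Hence $\Gamma$ is the group of those automorphisms of the Satake diagram of $\mk{g}$ that send each de Rham factor of $M$ to an isometric one.

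Define $G^\sharp_\Psi \subseteq I(B_\Psi)$ in the same way for $\tg_\Psi$. We call the $G^\sharp_\Psi$-orbit $[\F]$ of $\F$ its \textbf{inner class}.

Let $Z$ be the group of isometries fixing $o$ and preserving $\mk{a}$ and $\Lambda$. It acts on data in the evident way, and $I(M) = GZ$. An element of $Z \cap G^\sharp$ normalizes $\mk{q}_\varnothing$ and $\theta\mk{q}_\varnothing$, so it lies in $\mathbf{L}_\varnothing(\Rl) \subseteq \mathbf{L}_\Psi(\Rl)$. Such an element preserves $\Psi$, $[\F]$, and $E$. Consequently, $\Gamma = Z/(Z \cap G^\sharp)$ acts on the triples $(\Psi,[\F],E)$.

\begin{theorem}\label{congruence}
The actions of $H_{\Psi,\F,E}$ and $H_{\Psi',\F',E'}$ are orbit equivalent if and only if an element of $\Gamma$ maps $(\Psi,[\F],E)$ to $(\Psi',[\F'],E')$. Thus the orbit equivalence classes of hyperpolar actions on $M$ are in bijection with the $\Gamma$-orbits of such triples.
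\end{theorem}

We will recover the datum from the subalgebra $\mk{j} \subseteq \mk{g}$ generated by $\mk{d}$. By Lemma \ref{saturation}(1), it depends only on the orbits of the action.

\begin{lemma}\label{ideal}
Given a datum $(\Psi,\F,E)$, let $\Omega$ be the union of $\Psi$ and the set of simple roots that are orthogonal to $\Psi$ and vanish on $E$. Then the action of $H_{\Psi,\F,E}$ has
$$
\mk{j} = \tg_\Psi \oplus E \oplus \mk{n}_\Omega.
$$
In particular, $\mk{j}$ is an ideal of $\mk{q}_\Omega$, and $\mk{q}_\Omega = (\mk{j} \cap \mk{j}^\perp)^\perp$.
\end{lemma}

\begin{proof}
We first show that $\mk{j} = \mk{g}$ for an elementary action. The subalgebra $\mk{j}$ contains $\nu$, which lies in no proper ideal, and it is normalized by $\mk{h} + \nu$. So it suffices to check that $\mk{h} + \nu$ generates $\mk{g}$.

For (E1) and (E3), we may take $\mk{h}$ to be $\theta$-stable, and then $\mk{h} + \nu \supseteq \mk{p}$. For (E2) and (E4), we have $\mk{h} \supseteq \mk{l}'_\Phi \oplus (\mk{n}_\Phi \ominus \mk{v})$ and $\nu = (1-\theta)\mk{v}$, where $\Phi = \Lambda \setminus \{\alpha\}$. Taking brackets with $\mk{a}_\Phi$, we see that the generated subalgebra contains $\mk{v}$ and $\theta\mk{v}$. It thus contains $\mk{g}_\alpha$ and a nonzero vector of $\mk{g}_{-\alpha}$, hence all of $\mk{g}_{-\alpha}$ by (R1). So it contains $\mk{g}_{\pm\beta}$ for every simple root $\beta$, and it equals $\mk{g}$.

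Now consider a general datum. The space $\tg_\Psi \oplus E \oplus \mk{n}_\Omega$ is an ideal of $\mk{q}_\Omega \supseteq \mk{h}$ containing $\nu$, so it contains $\mk{j}$. Conversely, $\mk{j} \supseteq \tg_\Psi \oplus E$ by the elementary case. It follows that $\mk{j}$ is normalized by $\tg_\Psi + \mk{n}_\Psi \supseteq \mk{n}$. No $\alpha \in \Lambda \setminus \Omega$ vanishes on $(\mk{a} \cap \tg_\Psi) \oplus E$, so $\mk{g}_\alpha \subseteq \mk{j}$ for all such $\alpha$. By (R2), the ideal of $\mk{n}$ generated by these root spaces is $\mk{n}_\Omega$. This proves the formula for $\mk{j}$, which in turn gives $\mk{j} \cap \mk{j}^\perp = \mk{n}_\Omega = \mk{q}_\Omega^\perp$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{congruence}]
Data that differ by an element of $Z$ clearly give equivalent actions. For the ``if'' part, it thus remains to show that the action depends, up to equivalence, only on the inner class of $\F$. Elements of $\mathbf{L}_\Psi(\Rl)$ centralize $\mk{a}_\Psi$ and normalize $\mk{n}_\Psi$. So it suffices to prove that the natural map $\mathbf{L}_\Psi(\Rl) \to G^\sharp_\Psi$ is onto.

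Let $\mathbf{C}$ be the center of $\mathbf{L}_\Psi$. Since $\mathbf{G}$ is adjoint, the character group of $\mathbf{C}$ is freely generated by the simple roots of $\mk{g} \otimes \Cx$ that are not roots of $\mk{l}_\Psi \otimes \Cx$. Complex conjugation permutes these characters according to the arrows of the Satake diagram. Hence $\mathbf{C}$ is a product of copies of $\mathbb{G}_m$ and $\mathrm{Res}_{\Cx/\Rl}\mathbb{G}_m$, and $H^1(\Rl,\mathbf{C})$ is trivial by Hilbert's Theorem 90. Therefore $\mathbf{L}_\Psi(\Rl) \to (\mathbf{L}_\Psi/\mathbf{C})(\Rl)$ is onto, and the target has $G^\sharp_\Psi$ as a direct factor.

Conversely, let an isometry $g$ map the orbits of the first action onto those of the second. As $I(M) = GZ$, we may change the first datum by an element of $Z$ and assume $g \in G$. We have $g\mk{d} = \mk{d}'$ and $g\mk{j} = \mk{j}'$, so $g\mk{q}_\Omega = \mk{q}_{\Omega'}$ by Lemma \ref{ideal}. Distinct standard parabolic subalgebras are not conjugate, and parabolic subgroups are their own normalizers. Hence $\Omega = \Omega'$ and $g \in \mathbf{Q}_\Omega(\Rl)$. The connected group $\mathbf{Q}_\Omega$ preserves every ideal of its Lie algebra, so $\mk{j} = \mk{j}'$. This gives $\Psi = \Psi'$ and $E = E'$.

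Finally, let $\pi \colon \mk{q}_\Omega \to \tg_\Psi$ be the projection. It is a homomorphism, and $\pi \circ g = \bar{g} \circ \pi$ for some $\bar{g} \in G^\sharp_\Psi$. We have $\pi(\mk{h}) = \mk{h}_\Psi$ and $\pi(\nu) = \nu_\Psi$, so $\pi(\mk{d})$ is the subspace $\mk{d}_\F \subseteq \tg_\Psi$ attached to the action on $B_\Psi$. Likewise $\pi(\mk{d}') = \mk{d}_{\F'}$. Thus $\bar{g}\mk{d}_\F = \mk{d}_{\F'}$, and $\bar{g}\F = \F'$ by Lemma \ref{saturation}(1).
\end{proof}

\begin{remark}\label{hermann}
The orbits of an action (E1) determine $\sigma$, because the connected group with Lie algebra $\mk{g}^\sigma$ is saturated. Indeed, let $\sigma$ commute with $\theta$. Then $\mk{d}^\perp$ is $\theta$-stable with $\mk{p}$-part $\mk{p}^\sigma$. For $X \in \mk{d}^\perp \cap \mk{k}$, the operator $\ad(X)$ preserves $\mk{p}^\sigma$ and its complement $\mk{p}^{-\sigma}$ with respect to the Killing form. So $\sigma X - X$ centralizes $\mk{p}$ and vanishes.

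It follows that inner classes of Hermann actions are the same as $G^\sharp$-conjugacy classes of involutions. In particular, inner classes of diagonal actions correspond to isomorphisms between the Satake diagrams of the two factors.
\end{remark}

\section{Classification of cohomogeneity-one actions}\label{sec:c1}

In this section we work out the inner classes in cohomogeneity one. Table \ref{table} lists, up to orbit equivalence, the elementary cohomogeneity-one actions on irreducible spaces of rank at least two. Besides (E3) and (E4), it contains the subalgebras $\mk{g}^\sigma$ from Berger's classification \cite{Be} for which $\mk{g}^{\sigma\theta}$ has real rank one (compare \cite[Theorem 3.3]{BT04}). For a given $\mk{g}$, distinct entries have nonisometric singular orbits.

\begin{table}[ht]
\footnotesize
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{p{0.29\textwidth}p{0.65\textwidth}}
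\hline
$\mk{g}$ & $\mk{h}$ \\
\hline
$\mk{sl}(n,\Rl)$, $n \geqslant 3$ & $\mk{gl}(n-1,\Rl)$; \ $\mk{sp}(2,\Rl)$ if $n = 4$ \\
$\mk{sl}(n,\Cx)$, $n \geqslant 3$ & $\mk{gl}(n-1,\Cx)$; \ $\mk{sl}(3,\Rl)$ if $n = 3$; \ $\mk{sp}(2,\Cx)$ if $n = 4$ \\
$\mk{sl}(n,\Hq)$, $n \geqslant 3$ & $\mk{gl}(n-1,\Hq) \oplus \mk{sp}(1)$; \ $\mk{sl}(3,\Cx) \oplus \mk{u}(1)$ if $n = 3$ \\
$\mk{so}(p,q)$, $(p,q) \neq (2,2),(3,3)$ & $\mk{so}(p-1,q)$; \ $\mk{so}(p,q-1)$; \newline $\mk{u}(1,m)$ if $(p,q) = (2,2m)$; \ $\mk{g}_2^2$ if $(p,q) = (3,4)$ \\
$\mk{su}(p,q)$, $(p,q) \neq (2,2)$ & $\mk{u}(p-1,q)$; \ $\mk{u}(p,q-1)$; \newline $\mk{sp}(1,m)$ if $(p,q) = (2,2m)$; \ $\mk{sp}(3,\Rl)$ if $(p,q) = (3,3)$ \\
$\mk{sp}(p,q)$ & $\mk{sp}(p-1,q) \oplus \mk{sp}(1)$; \ $\mk{sp}(p,q-1) \oplus \mk{sp}(1)$ \\
$\mk{so}(n,\Cx)$, $n = 5$ or $n \geqslant 7$ & $\mk{so}(n-1,\Cx)$; \ $\mk{g}_2^\Cx$ if $n = 7$ \\
$\mk{so}^*(2n)$, $n \geqslant 5$ & $\mk{so}^*(2n-2) \oplus \mk{u}(1)$ \\
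$\mk{sp}(n,\Fd)$, $n \geqslant 3$, $\Fd = \Rl,\Cx$ & $\mk{sp}(n-1,\Fd) \oplus \mk{sp}(1,\Fd)$ \\
$\mk{e}_6^2$ & $\mk{f}_4^4$ \\
$\mk{e}_6^{-14}$ & $\mk{f}_4^{-20}$ \\
$\mk{e}_6^{-26}$ & $\mk{so}(1,9) \oplus \Rl$; \ $\mk{sl}(3,\Hq) \oplus \mk{sp}(1)$ \\
$\mk{f}_4^4$ & $\mk{so}(4,5)$ \\
$\mk{f}_4^\Cx$ & $\mk{so}(9,\Cx)$ \\
$\mk{g}_2^2$ & $\mk{sl}(3,\Rl)$; \ $\mk{su}(1,2)$; \ (E4) \\
$\mk{g}_2^\Cx$ & $\mk{sl}(3,\Cx)$; \ (E4) \\
\hline
\end{tabular}
\medskip
\caption{Here $2 \leqslant p \leqslant q$. If $p = q$, the first two entries of the row count as one.}\label{table}
\end{table}

\begin{theorem}\label{c1}
Let $M$ be a Riemannian symmetric space of noncompact type. Every cohomogeneity-one action on $M$ is orbit equivalent to one of the following. Two of these actions are orbit equivalent if and only if they appear in the same item and their parameters differ by an element of $\Gamma$.
\begin{enumerate}[\normalfont (1)]
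\item The action with Lie algebra $(\mk{a} \ominus \ell) \oplus \mk{n}$. The parameter is the line $\ell \subseteq \mk{a}$.
\item The canonical extension of a cohomogeneity-one action on a hyperbolic space $B_{\{\alpha\}}$ whose orbits are not horospheres. The parameters are $\alpha \in \Lambda$ and the orbit equivalence class of the action on $B_{\{\alpha\}}$. These classes are listed in \cite{BT07} and \cite{DDR}.
\item The canonical extension of a diagonal action on $B_{\{\alpha\}} \times B_{\{\beta\}}$. The parameters are an unordered pair $\{\alpha,\beta\}$ of orthogonal simple roots and an isomorphism between the Satake diagrams of $\tg_{\{\alpha\}}$ and $\tg_{\{\beta\}}$.
\item The canonical extension of an action on $B_\Psi$ from Table {\normalfont\ref{table}}. The parameters are a connected subset $\Psi \subseteq \Lambda$ with $|\Psi| \geqslant 2$, an entry of the table for $\tg_\Psi$, and, in the following two cases only, a marked node:
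\begin{enumerate}[\normalfont (a)]
\item for $\mk{so}(3,4) \subset \mk{so}(4,4)$ and $\mk{so}(7,\Cx) \subset \mk{so}(8,\Cx)$, one of the three end nodes of $\Psi$;
\item for $\mk{u}(1,m) \subset \mk{so}(2,2m)$ with $m \geqslant 3$ odd, one of the two half-spin nodes of the Satake diagram of $\tg_\Psi$.
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{proof}
A datum gives cohomogeneity one in exactly two situations. Either $\Psi = \varnothing$ and $\dim E = 1$, or $E = 0$ and $\F$ comes from a single elementary action of cohomogeneity one. The cohomogeneity of a diagonal action is the rank of either factor. On a hyperbolic space, Theorems \ref{classification} and \ref{congruence} show that the elementary actions are the cohomogeneity-one actions whose orbits are not horospheres. So Theorem \ref{classification} gives the list. By Theorem \ref{congruence}, it remains to check that the stated parameters describe the inner classes. For (1) there is nothing to check, and for (3) this is Remark \ref{hermann}.

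For (2) and (4), put $\Gamma_\Psi = I(B_\Psi)/G^\sharp_\Psi$. The inner classes within the congruence class of $\F$ correspond to the cosets in $\Gamma_\Psi$ of the image of the stabilizer of $\F$.

In rank one, $\Gamma_\Psi$ has order two for $\Rl H^{2k+1}$ and for $\Cx H^n$ with $n \geqslant 2$, and it is trivial otherwise. On a real hyperbolic space, $\F$ contains a totally geodesic subspace, so it is preserved by a reflection in a hyperplane. On $\Cx H^n$, complex conjugation preserves the totally geodesic singular orbits $\Cx H^k$ and $\Rl H^n$. It also maps a subspace $\mk{v} \subseteq \Cx^{n-1}$ as in (E2) to one with the same dimension and constant K\"ahler angle, and such subspaces are congruent under $\mathrm{U}(n-1)$ by \cite{BB}. So in (2) each congruence class is a single inner class.

Now consider Table \ref{table}. If $\tg_\Psi$ is complex, every entry is preserved by an antilinear automorphism, namely $\theta$ or, for (E4), conjugation with respect to the split form. In that case we need only look at complex linear automorphisms. With this convention, outer automorphisms exist only in types $A$, $D$, and $E_6$. They form a group of order at most two, except for $\mk{so}(4,4)$ and $\mk{so}(8,\Cx)$, where the group is $S_3$. In the standard realizations, the following outer automorphisms preserve $\mk{h}$:
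\begin{itemize}
\item $\theta$, for $\mk{sl}(n,\Rl)$, $\mk{sl}(n,\Hq)$, and $\mk{e}_6^{-26}$;
\item $X \mapsto -X^T$, for $\mk{sl}(n,\Cx)$, $\mk{su}(p,q)$, and $\mk{so}^*(2n) \subset \mk{su}(n,n)$ with $n$ odd (for even $n \geqslant 6$, the Satake diagram of $\mk{so}^*(2n)$ has no symmetries);
\item the defining involution $\sigma$, for $\mk{e}_6^2$, $\mk{e}_6^{-14}$, and the stabilizers of a vector in $\mk{so}(p,q)$ and $\mk{so}(n,\Cx)$ with $p+q$ and $n$ even;
\item complex conjugation of $\Cx^{1,m}$, which has determinant $(-1)^{m+1}$, for $\mk{u}(1,m) \subset \mk{so}(2,2m)$ with $m$ even.
\end{itemize}
So there is a single inner class outside cases (a) and (b). There are at most three in case (a) and at most two in case (b).

These bounds are attained, because the subalgebras in question are not even conjugate over $\Cx$. In case (a), each of the three triality images of $\mk{so}(7,\Cx)$ fixes a nonzero vector in exactly one of the three $8$-dimensional fundamental representations, and this singles out an end node. In case (b), the complexification of $\mk{h}$ is conjugate to the Levi subalgebra $\mk{gl}(m+1,\Cx)$ obtained by deleting a half-spin node. Since $m+1$ is even, the two choices are not conjugate under $\mathrm{SO}(2m+2,\Cx)$, and $\Gamma_\Psi$ interchanges them. Both markings are compatible with isomorphisms of Satake diagrams, which completes the proof.
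\end{proof}

Theorem \ref{c1} classifies the connected properly embedded homogeneous hypersurfaces in $M$ up to congruence. By Lemma \ref{saturation}(1), a congruence between two such hypersurfaces is an orbit equivalence between their actions. It therefore remains to compare the orbits of a single action.
\begin{itemize}
\item In (1), the group $\exp(\mk{a})$ permutes the orbits transitively, so they form one congruence class.
\item If there is a singular orbit, it is unique. The congruence classes are then the tubes around it, one for each radius $t > 0$.
\item The remaining actions are those in (2) that come from (E2) with $\dim \mk{v} = 1$. Apply \cite{BT03} to the de Rham factor containing $B_{\{\alpha\}}$. There is a unique minimal orbit, and the two orbits at a given positive distance from it are congruent. So there is one class for each distance $t \geqslant 0$.
\end{itemize}

\begin{remarks}\leavevmode
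\begin{enumerate}[1.]
\item For the spaces studied in \cite{So}, item (3) is empty, item (4) has $\Psi = \Lambda$, and no markings occur. We recover the three lists obtained there.
\item The space $\mathrm{SL}(4,\Cx)/\mathrm{SU}(4)$ has the boundary component $\Rl H^3 \times \Rl H^3$. All diagonal actions on this component are orbit equivalent. Their canonical extensions, however, form two classes, according to whether the isomorphism between the two copies of $\mk{sl}(2,\Cx)$ is linear or antilinear.
\item For the space with $\mk{g} = \mk{e}_8^8$, the group $\Gamma$ is trivial. Item (2) gives $16$ actions and item (3) gives $21$. In item (4), the $28$ subdiagrams of type $A_k$ with $k \geqslant 2$ give one action each, and the $7$ of type $A_3$ give one more each. The subdiagram $D_4$ gives $3$ actions, and the larger subdiagrams of type $D$ give $4$ in total. The cohomogeneity-one actions on this space are thus parametrized by $\Rl P^7$ together with exactly $79$ further points.
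\end{enumerate}
\end{remarks}

\begin{thebibliography}{99}

\bibitem{Be} M. Berger, \emph{Les espaces sym\'etriques noncompacts}, Ann. Sci. \'Ecole Norm. Sup. 74 (1957), 85--177.

\bibitem{BB} J. Berndt and M. Br\"uck, \emph{Cohomogeneity one actions on hyperbolic spaces}, J. Reine Angew. Math. 541 (2001), 209--235.

\bibitem{BDT} J. Berndt, J. C. D\'iaz-Ramos, and H. Tamaru, \emph{Hyperpolar homogeneous foliations on symmetric spaces of noncompact type}, J. Differential Geom. 86 (2010), 191--235.

\bibitem{BD} J. Berndt and M. Dom\'inguez-V\'azquez, \emph{Cohomogeneity one actions on some noncompact symmetric spaces of rank two}, Transform. Groups 20 (2015), 921--938.

\bibitem{BT03} J. Berndt and H. Tamaru, \emph{Homogeneous codimension one foliations on noncompact symmetric spaces}, J. Differential Geom. 63 (2003), 1--40.

\bibitem{BT04} J. Berndt and H. Tamaru, \emph{Cohomogeneity one actions on noncompact symmetric spaces with a totally geodesic singular orbit}, Tohoku Math. J. 56 (2004), 163--177.

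\bibitem{BT07} J. Berndt and H. Tamaru, \emph{Cohomogeneity one actions on noncompact symmetric spaces of rank one}, Trans. Amer. Math. Soc. 359 (2007), 3425--3438.

\bibitem{BT13} J. Berndt and H. Tamaru, \emph{Cohomogeneity one actions on symmetric spaces of noncompact type}, J. Reine Angew. Math. 683 (2013), 129--159.

\bibitem{BoT} A. Borel and J. Tits, \emph{\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs.~I}, Invent. Math. 12 (1971), 95--104.

\bibitem{DDO} J. C. D\'iaz-Ramos, M. Dom\'inguez-V\'azquez, and T. Otero, \emph{Cohomogeneity one actions on symmetric spaces of noncompact type and higher rank}, Adv. Math. 428 (2023), arXiv:2202.05138.

\bibitem{DDR} J. C. D\'iaz-Ramos, M. Dom\'inguez-V\'azquez, and A. Rodr\'iguez-V\'azquez, \emph{Homogeneous and inhomogeneous isoparametric hypersurfaces in rank one symmetric spaces}, J. Reine Angew. Math. 779 (2021), 189--222.

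\bibitem{Kn} A. W. Knapp, \emph{Lie groups beyond an introduction}, 2nd ed., Birkh\"auser, 2002.

\bibitem{Koi} N. Koike, \emph{Complex hyperpolar actions with a totally geodesic orbit}, Osaka J. Math. 44 (2007), 491--503.

\bibitem{Ko02} A. Kollross, \emph{A classification of hyperpolar and cohomogeneity one actions}, Trans. Amer. Math. Soc. 354 (2002), 571--612.

\bibitem{Ko11} A. Kollross, \emph{Duality of symmetric spaces and polar actions}, J. Lie Theory 21 (2011), 961--986.

\bibitem{Ko17} A. Kollross, \emph{Hyperpolar actions on reducible symmetric spaces}, Transform. Groups 22 (2017), 207--228.

\bibitem{Mo55} G. D. Mostow, \emph{Self-adjoint groups}, Ann. of Math. 62 (1955), 44--55.

\bibitem{Mo56} G. D. Mostow, \emph{Fully reducible subgroups of algebraic groups}, Amer. J. Math. 78 (1956), 200--221.

\bibitem{OST} T. Otero, I. Solonenko, and H. Tamaru, \emph{Cohomogeneity one actions on symmetric spaces of mixed type}, arXiv:2606.19323.

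\bibitem{PT} R. S. Palais and C.-L. Terng, \emph{A general theory of canonical forms}, Trans. Amer. Math. Soc. 300 (1987), 771--789.

\bibitem{SS} V. Sanmart\'in-L\'opez and I. Solonenko, \emph{Classification of cohomogeneity-one actions on symmetric spaces of noncompact type}, arXiv:2501.05553.

\bibitem{So} I. Solonenko, \emph{Classification of homogeneous hypersurfaces in some noncompact symmetric spaces of rank two}, arXiv:2109.14399.

\bibitem{Ti} J. Tits, \emph{Classification of algebraic semisimple groups}, Proc. Sympos. Pure Math. 9, Amer. Math. Soc., 1966, 33--62.

\end{thebibliography}

\end{document}
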